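\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thesection.\arabic{thm}\ }}{\medskip}
\newenvironment{ex}{\medskip\refstepcounter{thm}
\noindent{\bf Example \thesection.\arabic{thm}\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof}:\ }{\hfill$\square$\medskip}
\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{{\rm d}}
\def\G{{\rm G}_2}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\dv{\mathop{\rm div}\nolimits}
\def\curl{\mathop{\rm curl}\nolimits}
\def\sind{\mathop{\text{\rm s-ind}}\nolimits}
\begin{document}
\title{Associative Cones of Stability Index One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines which cones in $\R^7$ can model a conical
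singularity of an associative 3-fold in a generic one-parameter family
of $\G$ structures.

Local models for associative singularities are plentiful. There are the
cones of Bryant \cite{Bryant}, the special Lagrangian (SL) cones of
\cite{Haskins1} and \cite{HasKap}, and the singular and asymptotically
conical examples of Lotay \cite{Lotay}. The proposals of Joyce
\cite{Joyce} and of Doan and Walpuski \cite{DoWa} for counting
associative 3-folds, however, depend only on the singularities of
codimension at most one. Joyce describes two cones of codimension one,
the Harvey--Lawson $T^2$-cone and a transverse pair of planes. He
identifies the completeness of his list of such singularities as one of
the main difficulties in his conjectures.

Bera \cite{Bera} showed that the codimension of a conical singularity is
an integer $\sind(C)$ attached to the cone $C$, its \emph{stability
index}, and asked for all cones of stability index 0 or 1
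\cite[Question 1.2]{Bera}. We give the complete answer.

\medskip
\noindent{\bf Main Theorem}\ {\it Let $C$ be an associative cone in
$\R^7$ with nonsingular link, other than a plane. Then
$\sind(C)\geq2$, unless $C$ is a Harvey--Lawson $T^2$-cone or a
transverse pair of planes, in which case $\sind(C)=1$.}
\medskip

No assumption is made on the genus, area or symmetry of the link. It
follows that, along a generic path of coclosed $\G$ structures, a
conically singular associative 3-fold has exactly one singular point,
which is modelled on one of Joyce's two cones.

We fix notation in $\S$\ref{cones}. In $\S$\ref{index} we review the
results of \cite{Bera}, which settle the SL case and reduce the problem
to counting the eigenvalues in $(-2,2)$ of a Dirac operator $D$ on the
link. Translations account for 14 of these. We must find four more
whenever the cone spans $\R^7$.

The next two sections estimate a weighted trace of $D$ over the linear
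vector fields. In $\S$\ref{first} we bound it below by 28, using an
endomorphism which anticommutes with $D$ up to a bounded error. In
$\S$\ref{second} we use the Hodge decomposition on the link to bound the
contribution of the translations from above. The second fundamental form
appears in neither estimate, which is why they hold for every genus. In
$\S$\ref{class} we see that two further eigenvalues cannot make up the
difference, and deduce the classification.

The use of normal projections of constant vectors as test fields goes
back to Simons \cite{Simons}. Multiplying by coordinate functions and
summing over a basis is the standard route to universal eigenvalue
inequalities; see \cite{EHI} and \cite{EHIS}. Small Laplace eigenvalues
are used to bound the Morse index of minimal submanifolds in \cite{BeKe}.
The plain sum rule obtained in this way does not suffice here, and our
two inequalities refine it.

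\section{Associative Cones}
\label{cones}

We follow the conventions of \cite{Lotay}, and refer to \cite{HarLaw} for
the basic facts.

\begin{dfn}
The group $\G$ is the stabiliser in ${\rm GL}(7,\R)$ of
\begin{equation}\label{phi}
\varphi=\d{\bf x}_{123}+\d{\bf x}_{145}+\d{\bf x}_{167}+\d{\bf x}_{246}
-\d{\bf x}_{257}-\d{\bf x}_{347}-\d{\bf x}_{356}.
\end{equation}
The \emph{cross product} is defined by $\langle u\times v,w\rangle=
\varphi(u,v,w)$, and a 3-fold is \emph{associative} if it is calibrated
by $\varphi$.

An \emph{associative cone} is a set $C=\{rx:r\geq0,\ x\in\Sigma\}$ such
that $C\setminus\{0\}$ is associative. Here the \emph{link} $\Sigma$ is a
closed embedded surface in $\mathcal{S}^6$, which need not be connected.
We call $C$ \emph{full} if it lies in no hyperplane.
\end{dfn}

If $v$ is a unit vector then $v^\perp\cong\C^3$, and $\varphi$ restricts
to the SL calibration on $v^\perp$. Thus a cone which is not full is SL.

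\begin{ex}\label{two}
A \emph{Harvey--Lawson $T^2$-cone} is the image under an element of $\G$
of
$$\{(0,z_1,z_2,z_3)\in\R\oplus\C^3:|z_1|=|z_2|=|z_3|,\
z_1z_2z_3\in[0,\infty)\}.$$
A \emph{transverse pair of planes} is a union of two associative 3-planes
meeting only at 0. Neither cone is full.
\end{ex}

Let $x$ be the position vector on $\Sigma$ and write $Jv=x\times v$.
Then $J$ is a complex structure on $x^\perp$ which preserves $T\Sigma$
and the normal bundle $N$ of $\Sigma$ in $\mathcal{S}^6$. We denote the
components of a vector $v$ in these bundles by $v^\top$ and $v^N$. We use
local orthonormal frames $e_1$, $e_2=Je_1$ of $T\Sigma$, and write
$\partial_i$ for the derivative along $e_i$. For $X\in T\Sigma$, define
an endomorphism of $N$ by $\gamma(X)s=J(X\times s)$, and put
$\gamma_i=\gamma(e_i)$.

\begin{prop}\label{algebra}
Let $V$ be the span of $x,e_1,e_2$.
\begin{itemize}
\item[{\rm(i)}] We have $e_1\times e_2=x$, $V\times N\subseteq N$ and
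$N\times N\subseteq V$.
\item[{\rm(ii)}] On $N$, the maps $J$, $E_1=e_1\times{}$ and
$E_2=e_2\times{}$ are anticommuting orthogonal complex structures with
$E_2=E_1J$. Hence $\gamma_1=-E_2$ and $\gamma_2=E_1=\gamma_1J$.
\end{itemize}
\end{prop}

\begin{proof}
As $\G$ is transitive on orthonormal pairs, we may take $x,e_1,e_2$ to be
the first three coordinate vectors and read off the result from \eq{phi}.
\end{proof}

All integrals over $\Sigma$ are taken with respect to the area measure
divided by the total area. We write $(\,,\,)$ and $\|\,.\,\|$ for the
corresponding $L^2$ product and norm, and $\Delta$ for the nonnegative
Laplacian. Since $\Sigma$ is minimal in $\mathcal{S}^6$, the \emph{linear
functions} $\ell_v=\langle v,x\rangle$ satisfy $\Delta\ell_v=2\ell_v$.
From $v=\ell_vx+\nabla\ell_v+v^N$ we get
\begin{equation}\label{gram}
(v^N,w^N)=\langle v,w\rangle-3(\ell_v,\ell_w)
\end{equation}
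for $v,w\in\R^7$. If $f_1,f_2,f_3$ are linear functions, then pairing
$\Delta(f_2f_3)=4f_2f_3-2\langle\nabla f_2,\nabla f_3\rangle$ with $f_1$
gives
\begin{equation}\label{triple}
\int_\Sigma f_1\langle\nabla f_2,\nabla f_3\rangle=\int_\Sigma f_1f_2f_3.
\end{equation}

\section{The Stability Index}
\label{index}

By McLean \cite{McLean}, the infinitesimal deformations of an associative
3-fold are the normal fields annihilated by the operator
$\sum_ie_i\times\nabla^N_{e_i}$, where the sum is over an orthonormal
tangent frame. On a cone this operator sends $r^\lambda s$, for a section
$s$ of $N$, to $r^{\lambda-1}J(\lambda+1-D)s$, where
\begin{equation*}
Ds=s+\gamma_1(\partial_1s)^N+\gamma_2(\partial_2s)^N.
\end{equation*}
The homogeneous deformations of rate $\lambda$ therefore form a space of
dimension $d_\lambda=\dim\ker(D-\lambda-1)$. We collect the properties of
$D$ that we need.

\begin{prop}\label{dirac}
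\begin{itemize}
\item[{\rm(i)}] The operator $D$ is elliptic and self-adjoint, and
$DJ=-JD$.
\item[{\rm(ii)}] For any smooth $F:\Sigma\rightarrow\R^7$ we have
$(D-1)F^N=\sum_i\gamma_i(\partial_iF)^N$.
\item[{\rm(iii)}] For $v\in\R^7$ we have $Dv^N=v^N$. If $v\neq0$ and $C$
is not a plane, then $v^N\not\equiv0$.
\end{itemize}
\end{prop}

\begin{proof}
The symbol of $D$ is $\gamma$, so $D$ is elliptic. By Proposition
\ref{algebra},
$$\langle(D-1)s,s'\rangle=\varphi(e_1,\partial_2s,s')-
\varphi(e_2,\partial_1s,s').$$
Symmetry follows by applying Stokes' Theorem to the 1-form
$\varphi(\d x,s,s')$. Since $\partial_i(Js)=e_i\times s+J\partial_is$, we
have $(D-1)Js=-2Js-J(D-1)s$. This proves (i).

Let $B$ be the second fundamental form of $\Sigma$ in $\mathcal{S}^6$.
Differentiating $x\times X$ shows that $B(JX,Y)=JB(X,Y)$. The two sides
of (ii) differ by
$$\textstyle\sum_i\gamma_iB(e_i,F^\top)
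=\gamma_1\bigl(B(e_1,F^\top)+JB(Je_1,F^\top)\bigr)=0.$$
This gives (ii) and the first part of (iii). If $v^N\equiv0$ and
$v\neq0$, then $C$ is invariant under translation along $v$. Near 0 it is
then a translate of a nonsingular part of itself, so it is a plane.
\end{proof}

\begin{dfn}
Let $2n(C)$ be the number of eigenvalues of $D$ in $(-2,2)$, counted with
real multiplicity. This number is even by Proposition \ref{dirac}(i). The
\emph{lower stability index} and the \emph{stability index} of $C$,
introduced in \cite[$\S$1]{Bera}, are
\begin{align*}
\sind_-(C)&=\tfrac12d_{-1}+\textstyle\sum_{-1<\lambda<1}d_\lambda-7=n(C)-7,\\
\sind(C)&=\sind_-(C)+d_1-\dim\mathcal{Z}.
\end{align*}
Here $\mathcal{Z}$ is the product of the strata of the moduli space of
links which contain the components of $\Sigma$. We need only the fact
that $\sind(C)\geq\sind_-(C)$ \cite[Remark 1.8]{Bera}.
\end{dfn}

A compact associative 3-fold in a 7-manifold with a $\G$ structure is
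\emph{conically singular} if it has a finite, nonzero number of singular
points, and near each it is a normal graph over a non-planar associative
cone, decaying with its derivatives at a rate $O(r^\nu)$, $\nu>1$. The
meaning of the stability index is given by the next result
\cite[Theorem 1.17]{Bera}.

\begin{thm}\label{beragen}
There is a comeagre set of coclosed $\G$ structures on a 7-manifold for
which every conically singular associative 3-fold, with cones
$C_1,\ldots,C_k$, satisfies $\sum_i\sind(C_i)\leq0$. There is a comeagre
set of smooth paths of coclosed $\G$ structures along which every such
3-fold satisfies $\sum_i\sind(C_i)\leq1$.
\end{thm}

For SL cones the classification is due to Bera
\cite[Theorem 1.10]{Bera}, building on work of Haskins. We recall why the
lower bound holds.

\begin{thm}\label{SL}
The cones of Example \ref{two} have $\sind=\sind_-=1$. Any other
non-planar associative cone $C$ which is not full has $n(C)\geq9$.
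\end{thm}

\begin{proof}
The first statement is \cite[Theorem 1.10(iii)]{Bera}. The number $n$ is
additive over the components of $\Sigma$. By Proposition
\ref{dirac}(iii), a great sphere contributes at least 4 and any other
component at least 7. We may therefore assume that $\Sigma$ is connected.
Its genus $g$ is positive by \cite[Theorem B]{Haskins1}.

Let $v$ be a unit vector orthogonal to $C$. Proposition \ref{algebra}
gives
$$D(fv)=fv-(J\nabla f)\times v,\qquad
D(X\times v)=(\curl X)v-(\dv X)Jv$$
for functions $f$ and tangent fields $X$. Harmonic fields thus give $2g$
elements of $\ker D$. Hence $n(C)\geq7+g$, which deals with $g\geq2$.

If $\Delta f=\alpha(\alpha+1)f$ with $0<\alpha<2$, then
$\alpha fv+(J\nabla f)\times v$ has eigenvalue $-\alpha$. It is
orthogonal to $Jv$, which has eigenvalue $-1$. So for $g=1$ we have
$n(C)\geq2+l$, where $l$ is the number of eigenvalues of $\Delta$ in
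$(0,6)$. Haskins \cite{Haskins2} proves that $l\geq6$ for an SL
$T^2$-cone, with equality only for the Harvey--Lawson cone.
\end{proof}

Less is known for full cones. Bera \cite[Theorem 1.10]{Bera} shows that
$\sind_-\geq1$ when the link is a torus and, using work of Madnick
\cite{Madnick}, that $\sind_->4$ when the link has null torsion. Ball and
Madnick \cite{BaMa} find $\sind_-=30$ for the cone on the Bor\r{u}vka
sphere. Our aim is to prove that $n(C)\geq9$ for every full cone.

\section{The First Inequality}
\label{first}

For this section and the next we fix a full associative cone $C$. Let
$(\psi_j)$ be an orthonormal basis of $L^2(N)$ with $D\psi_j=\mu_j\psi_j$.
A \emph{linear field} is the restriction to $\Sigma$ of a linear map
$\R^7\rightarrow\R^7$. We write $\Pi$ for the orthogonal projection of
$L^2(\Sigma,\R^7)$ onto the linear fields. We shall bound
$\sum_jh(\mu_j)\|\Pi\psi_j\|^2$ from below, for a function $h$ which is
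positive only on $(-2,2)$. All the fields that we expand are smooth, so
all our series converge absolutely.

\subsection{An almost anticommuting endomorphism}

Let $\mathcal{E}=\Hom(\R^7,N)$, with the Hilbert--Schmidt metric. We let
$D$ act on its sections by $(Dy)(v)=D(y(v))$ for constant $v\in\R^7$.
Define
$$(\varepsilon y)(v)=Jy(Jv),\qquad
(Ay)(v)=\sum_ie_i\times y(e_i\times v),\qquad
\Gamma y=\sum_i\gamma_iy(e_i).$$
The endomorphism $\varepsilon$ of $\mathcal{E}$ is symmetric. It vanishes
on $\Hom(\R x,N)$ and is an involution on each of $\Hom(T\Sigma,N)$ and
$\Hom(N,N)$. Thus $y$ is determined by the five orthogonal components
$y(x)$, $y_T^\pm$ and $y_N^\pm$, where the sign is the eigenvalue of
$\varepsilon$.

\begin{prop}\label{anti}
We have $D\varepsilon+\varepsilon D=A$ and $D(y(x))=(Dy)(x)+\Gamma y$.
Moreover, $Ay_N^+=0$, $|Ay_N^-|=2|y_N^-|$, $|\Gamma y|^2=2|y_T^+|^2$ and
$$\langle Ay,y\rangle=\langle Ay_N^-,y_N^-\rangle-2\langle y(x),\Gamma y\rangle.$$
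\end{prop}

\begin{proof}
For a variable vector $F$, the Leibniz rule gives
$D(y(F))=(Dy)(F)+\sum_i\gamma_iy(\partial_iF)$. Taking $F=x$ gives the
second identity. Taking $F=x\times v$, and using $DJ=-JD$ and
$-J\gamma_i=E_i$, gives the first.

By Proposition \ref{algebra}, $A$ preserves $\Hom(N,N)$ and $\Hom(V,N)$.
On the former,
$$Ay=E_1yE_1+E_2yE_2=E_1(y-\varepsilon y)E_1.$$
On the latter, $(Ay)(x)=-\Gamma y$ and $(Ay)(e_i)=\gamma_iy(x)$. Finally,
$\Gamma y=\gamma_1(y(e_1)+Jy(e_2))=2\gamma_1y_T^+(e_1)$. The remaining
statements follow.
\end{proof}

If $A$ were zero, an eigenvector of $\varepsilon$ with eigenvalue $-1$
would have a symmetric spectral measure. The next result is a substitute
for this symmetry.

\begin{prop}\label{resolvent}
Suppose that $0<\delta\leq1$ and $\eta>0$ satisfy
$\delta(1+\delta+\delta\eta^2)\geq1$, and put $a=\frac12(1-\delta)$. If
$w$ is a smooth section of $\mathcal{E}$ with $\varepsilon w=-w$, then for
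either choice of sign
\begin{equation}\label{res}
\Bigl((1\mp D)\bigl((D\mp a)^2+\eta^2\bigr)^{-1}w,\,w\Bigr)\geq0.
\end{equation}
\end{prop}

\begin{proof}
We complexify $\mathcal{E}$, using Hermitian products, and set
$\zeta=\pm a+i\eta$ and $y=(D-\zeta)^{-1}w$. The left-hand side of
\eq{res} is $I=(1-a)\|y\|^2\mp\Re(w,y)$. Since $\varepsilon w=-w$,
$$\Re(w,y)=-\Re\bigl((D-\zeta)y,\varepsilon y\bigr)
=-\tfrac12(Ay,y)\pm a(\varepsilon y,y).$$
Therefore
$$I=(1-a)\|y\|^2-a(\varepsilon y,y)\pm\tfrac12(Ay,y).$$
By Proposition \ref{anti}, the components $y_N^+$, $y_N^-$ and $y_T^-$
contribute nonnegatively to $I$. Writing $u=y(x)$, we are left with
$$I\geq\tfrac12(1+\delta)\|u\|^2+\tfrac12\delta\|\Gamma y\|^2
\mp\Re(u,\Gamma y).$$
Now $w(x)=-(\varepsilon w)(x)=0$, so $\Gamma y=(D-\zeta)u$ by Proposition
\ref{anti}. Put $u'=(D\mp a)u$. Then
$\|\Gamma y\|^2=\|u'\|^2+\eta^2\|u\|^2$ and $\Re(u,\Gamma y)=(u,u')$.
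Completing the square in $u'$ gives
$2I\geq(1+\delta+\delta\eta^2-\delta^{-1})\|u\|^2\geq0$.
\end{proof}

We use the upper sign with $\delta=0.23$ and the lower sign with
$\delta=0.1$, choosing $\eta$ so that the denominators in \eq{res} are
$$p_1(\mu)=\mu^2-0.77\mu+14.46,\qquad p_2(\mu)=\mu^2+0.9\mu+247.8.$$
In the two cases $\eta^2>14$ and $\eta^2>247$, so the hypothesis of
Proposition \ref{resolvent} holds. Every decimal appearing in an equality
in this paper is exact. We also write $L(\mu)=(\mu-2)(\mu+1)$.

\begin{prop}\label{measure}
Let $\rho$ be the measure on $\R$ which gives mass $\|\Pi\psi_j\|^2$ to
$\mu_j$ for each $j$. Then
\begin{gather*}
\int(4-\mu^2)\,\d\rho=28,\qquad\int L\,\d\rho=\int\mu L\,\d\rho=0,\\
\int\frac{(1-\mu)L^2}{p_1}\,\d\rho\geq0,\qquad
\int\frac{(1+\mu)L^2}{p_2}\,\d\rho\geq0.
\end{gather*}
\end{prop}

\begin{proof}
For a linear function $f$ with $\|f\|=1$, define a section $\xi$ of
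$\mathcal{E}$ by $\xi(v)=fv^N$. As $C$ is full, the linear functions have
an orthonormal basis with seven elements. The measure $\rho$ is the sum
of the spectral measures of the seven corresponding sections $\xi$, so we
consider one at a time.

By Proposition \ref{dirac}, $\xi'=(D-1)\xi$ is given by
$\xi'(v)=\gamma(\nabla f)v^N$. Since $N$ has rank 4,
$$\|\xi\|^2=4,\qquad(\xi,\xi')=0,\qquad\|\xi'\|^2=4\|\nabla f\|^2=8.$$
Hence $4\|\xi\|^2-\|D\xi\|^2=4$.

Both $\xi$ and $\xi'$ lie in $\Hom(N,N)$, with $\varepsilon\xi=-\xi$ and
$\varepsilon\xi'=\xi'$. Thus $A\xi'=0$, and so $\varepsilon D\xi'=-D\xi'$.
It follows that $w=L(D)\xi=D\xi'-2\xi$ satisfies $\varepsilon w=-w$. In
particular $(w,\xi')=0$. Also $(w,\xi)=(\xi',D\xi)-8=0$. This proves the
equalities, and the inequalities are Proposition \ref{resolvent} applied
to $w$.
\end{proof}

\subsection{The weight function}

We now combine the five relations of Proposition \ref{measure}. The
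coefficients are chosen to make $h(0)+h(1)$ small, subject to $h\leq0$
outside $(-2,2)$.

\begin{dfn}
Let $h(\mu)=(4-\mu^2)k(\mu)$, where
$$k(\mu)=1-0.35\,\frac{(\mu+1)(2.63\mu+9.122)}{p_1(\mu)}
+0.056\,\frac{(\mu+1)(2.884\mu+246.8176)}{p_2(\mu)}\,.$$
\end{dfn}

\begin{prop}\label{weight}
\begin{itemize}
\item[{\rm(i)}] The function $k$ is positive on $\R$.
\item[{\rm(ii)}] $h(-1)=3$ and $h(1)<1.657$.
\item[{\rm(iii)}] $h(\mu)+h(-\mu)<6.68$ for $|\mu|\leq2$.
\item[{\rm(iv)}] $|h(\mu)|+|h(-\mu)|\geq3.66(\mu-2)$ for $\mu\geq2$.
\end{itemize}
\end{prop}

\begin{proof}
Multiplying out, we find
\begin{align*}
p_1p_2k={}&0.241004\mu^4+9.04728152\mu^3+31.962520448\mu^2\\
&-1008.360797296\mu+2991.899959776\\
={}&0.241(\mu^2+18.77\mu-111)^2\\
&+\mu^2(0.000004\mu^2+0.00014152\mu+0.007111548)\\
&+(0.55\mu^2-4.128257296\mu+22.538959776).
\end{align*}
The last two quadratics have negative discriminant, which proves (i).
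Substitution gives $k(-1)=1$, $k(1)<0.5521$ and $0.83<k(0)<0.835$, and
hence (ii).

Put $t=\mu^2$. The even part of $k$ is
$k_0=0.241004+0.35R_1(t)-0.056R_2(t)$, where
$$R_1(t)=\frac{18.299433t+418.006788}{(t+14.46)^2-0.5929t}\,,\qquad
R_2(t)=\frac{690.233t+115930.15728}{(t+247.8)^2-0.81t}\,.$$
On clearing denominators and comparing coefficients we see that, for
$t\geq0$,
$$\frac{18}{t+10}\leq R_1(t)\leq R_1(0),\qquad
\Bigl(1-\frac t{100}\Bigr)R_2(0)\leq R_2(t)\leq R_2(0)<1.9.$$
Thus $k_0\leq k(0)(1+\frac t4)$. For $t\leq4$ this gives
$2(4-t)k_0\leq8k(0)$, which proves (iii). For $\mu\geq2$ we have
$t+10\leq(\mu+2)^2$, so the inequality of arithmetic and geometric means
gives
$$k_0\geq0.134+\frac{6.3}{t+10}\geq\frac{1.83}{\sqrt{t+10}}
\geq\frac{1.83}{\mu+2}\,.$$
Multiplying by $2(\mu^2-4)$ proves (iv).
\end{proof}

\begin{thm}\label{thmfirst}
For a full associative cone, $\sum_jh(\mu_j)\|\Pi\psi_j\|^2\geq28$.
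\end{thm}

\begin{proof}
We have $(4-\mu^2)(\mu+1)=-(\mu+2)L$, and
\begin{align*}
(\mu+2)(2.63\mu+9.122)&=(\mu+1.4)p_1+(1-\mu)L,\\
(\mu+2)(2.884\mu+246.8176)&=(\mu+1.984)p_2-(1+\mu)L.
\end{align*}
Therefore
\begin{align*}
h={}&4-\mu^2+\bigl(0.35(\mu+1.4)-0.056(\mu+1.984)\bigr)L\\
&+0.35\,\frac{(1-\mu)L^2}{p_1}+0.056\,\frac{(1+\mu)L^2}{p_2}\,,
\end{align*}
and the result follows from Proposition \ref{measure}.
\end{proof}

\section{The Second Inequality}
\label{second}

Each translation field $z$ contributes twice to the sum in Theorem
\ref{thmfirst}: through $z$ at $\mu=1$ and through $Jz$ at $\mu=-1$. We
now show that $z$ and $Jz$ cannot both be close to linear fields.

\subsection{Pairs of linear fields}

Let $F=Sx$ be a linear field, with $S$ a constant matrix. Write
$F=qx+X+s$, where $X=F^\top$ and $s=F^N$, and put
$$Y=\sum_i\langle\partial_iF,x\rangle e_i,\qquad
t=\sum_i\langle\partial_iF,e_i\rangle,\qquad
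c=\langle\partial_1F,e_2\rangle-\langle\partial_2F,e_1\rangle.$$
Then $X+Y=\nabla q$ and $c=\curl X$. By minimality, $\dv X=t-2q$.
Transposing $S$ exchanges $X$ and $Y$ and leaves $q$ and $t$ unchanged,
so $\dv Y=t-2q$ as well. Hence
\begin{equation}\label{XY}
X=\tfrac12\nabla q+K,\qquad Y=\tfrac12\nabla q-K,\qquad\dv K=0,\qquad
t=2q-\tfrac12\Delta q.
\end{equation}

Now take two linear fields $F_1,F_2$, and label the objects above
accordingly. By the Hodge decomposition,
$$K_1=-J\nabla r_1+H_1,\qquad K_2=J\nabla r_2+H_2$$
for functions $r_1,r_2$ and harmonic fields $H_1,H_2$. Thus
$c_1=\Delta r_1$ and $c_2=-\Delta r_2$. Let $(f_l)$ be an orthonormal
basis of $L^2(\Sigma)$ with $\Delta f_l=\lambda_lf_l$, and define
$$a_j=(Js_1,\psi_j),\qquad b_j=(s_2,\psi_j),\qquad
q_{il}=(q_i,f_l),\qquad r_{il}=(r_i,f_l).$$
In these terms,
\begin{equation}\label{norms}
\|F_i\|^2=\|s_i\|^2+\sum_l\bigl((1+\tfrac14\lambda_l)q_{il}^2
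+\lambda_lr_{il}^2\bigr)+\|H_i\|^2.
\end{equation}

\begin{prop}\label{pairs}
For any two linear fields we have $\iota=0$, $\sigma\geq0$ and
$\tau\geq0$, where
\begin{align*}
\iota={}&\sum_j\mu_ja_jb_j+\sum_l\lambda_l(q_{2l}r_{1l}-q_{1l}r_{2l}),\\
\sigma={}&\sum_j\bigl(-L(-\mu_j)a_j^2-L(\mu_j)b_j^2+2(\mu_j^2-2)a_jb_j\bigr)
+{\sum}'\lambda(q^2-2qr),\\
\tau={}&\sum_j\bigl((1-\mu_j)a_j^2+(1+\mu_j)b_j^2-2a_jb_j\bigr)
+2\|JH_1-H_2\|^2\\
&+{\sum}'\lambda\bigl(\tfrac14(6-\lambda)q^2+(2-\lambda)r^2-(4-\lambda)qr\bigr).
\end{align*}
Here $\sum'$ is the sum over all the triples $(\lambda,q,r)=
(\lambda_l,q_{1l},r_{2l})$ and $(\lambda_l,q_{2l},r_{1l})$.
\end{prop}

\begin{proof}
Applying \eq{triple} to the components of $x$, $F_1$ and $F_2$ gives
\begin{equation}\label{cubic}
(JF_1,F_2)=\sum_i(e_i\times\partial_iF_1,F_2)
=\sum_i(J\partial_iF_1,\partial_iF_2).
\end{equation}
By Propositions \ref{algebra} and \ref{dirac}(ii),
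$\sum_ie_i\times\partial_iF=-JY+cx-J(D-1)s$. The first equality in
\eq{cubic} thus says that $J\nabla q_1-c_1x-DJs_1$ is $L^2$-orthogonal to
$F_2$. This is the equation $\iota=0$.

Let $G_i$ be the component of $\partial_iF_1+J\partial_iF_2$ orthogonal to
$x$, and put $U=G_1+JG_2$ and $W=G_1-JG_2$. The lengths of the tangential
and normal parts of $U$ and $W$ do not depend on the frame. We shall show
that $\sigma=\|U^\top\|^2$ and $\tau=\|W^N\|^2$.

We have $\|U\|^2=\Theta-\Omega$ and $\|W\|^2=\Theta+\Omega$, where
$\Theta=\int(|G_1|^2+|G_2|^2)$ and $\Omega=2\int\langle JG_1,G_2\rangle$.
By \eq{cubic},
$$\Theta=\sum_{i=1}^2\bigl(2\|F_i\|^2-\|Y_i\|^2\bigr)-2(JF_1,F_2).$$
Stokes' Theorem for the 1-form $\varphi(x,F,\d F)$, followed by
Propositions \ref{algebra} and \ref{dirac}(ii), gives
\begin{align*}
2\int\langle J\partial_1F,\partial_2F\rangle
&=\int\bigl(\varphi(F,\partial_1F,e_2)+\varphi(F,e_1,\partial_2F)\bigr)\\
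&=(s,(D-1)s)+(q,t)-(X,Y).
\end{align*}
The terms of $\langle JG_1,G_2\rangle$ involving both fields add up to
$$\langle\partial_1F_1,\partial_2F_2\rangle-
\langle\partial_2F_1,\partial_1F_2\rangle-\langle JY_1,Y_2\rangle,$$
and the first two of these cancel on integration. Therefore
$$\Omega=\sum_{i=1}^2\bigl((s_i,(D-1)s_i)+(q_i,t_i)-(X_i,Y_i)\bigr)
-2(JY_1,Y_2).$$

We now substitute \eq{XY}. Recall that $J$ exchanges exact and coexact
fields, preserves harmonic fields and anticommutes with $D$. We obtain
\begin{align*}
\Theta={}&\sum_j2(a_j^2+b_j^2-a_jb_j)+\|JH_1-H_2\|^2\\
&+{\sum}'\bigl((2+\tfrac14\lambda)q^2+\lambda r^2-\lambda qr\bigr),\\
\Omega={}&\sum_j\bigl((\mu_j-1)b_j^2-(\mu_j+1)a_j^2\bigr)+\|JH_1-H_2\|^2\\
&+{\sum}'\bigl((2-\tfrac34\lambda)q^2+\lambda r^2+\lambda qr\bigr).
\end{align*}
Finally, $\gamma_1U^N=(D-1)s_1-J(D-1)s_2$ and
$W^\top=(t_1-c_2)e_1+(t_2+c_1)e_2$. Hence
$$\|U^N\|^2=\sum_j\bigl((\mu_j+1)a_j-(\mu_j-1)b_j\bigr)^2,\quad
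\|W^\top\|^2={\sum}'\bigl((2-\tfrac12\lambda)q+\lambda r\bigr)^2.$$
Expanding shows that $\Theta-\Omega-\|U^N\|^2=\sigma$ and
$\Theta+\Omega-\|W^\top\|^2=\tau$, as required.
\end{proof}

\subsection{The contribution of a translation}

For a linear field $F$, let
$$P(F)=\sum_{|\mu_j|\geq2}|h(\mu_j)|\,(F,\psi_j)^2.$$
This does not depend on the choice of eigenbasis.

\begin{thm}\label{thmsecond}
Let $C$ be a full associative cone and let $v\in\R^7$ be a unit vector.
Put $m=\|\ell_v\|^2$ and $z=v^N/\|v^N\|$. Then
$$h(1)\|\Pi z\|^2+h(-1)\|\Pi Jz\|^2-P(\Pi z)-P(\Pi Jz)\leq3+0.315\,m.$$
\end{thm}

\begin{proof}
We have $m>0$ as $C$ is full, and $\|v^N\|^2=1-3m>0$ by \eq{gram} and
Proposition \ref{dirac}(iii). Take $F_1=\Pi z$ and $F_2=\Pi Jz$. Write
$\beta_i=\|F_i\|^2$ and $P=P(F_1)+P(F_2)$. By Proposition \ref{pairs},
\begin{equation}\label{Q}
35\beta_1+63\beta_2\geq Q:=35\|F_1\|^2+63\|F_2\|^2-4\sigma-3\tau-49\iota.
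\end{equation}
Using \eq{norms}, we find that $Q$ is a sum of terms of four kinds.

\smallskip\noindent(a) The harmonic fields give
$35\|H_1\|^2+63\|H_2\|^2-6\|JH_1-H_2\|^2\geq0$.

\smallskip\noindent(b) Each triple $(\lambda,q,r)=(\lambda_l,q_{2l},r_{1l})$
gives $63q^2+\lambda(29+3\lambda)(r-\frac12q)^2\geq0$.

\smallskip\noindent(c) Each triple $(\lambda,q,r)=(\lambda_l,q_{1l},r_{2l})$
gives
$$\tfrac14(140+\lambda+3\lambda^2)q^2+\lambda(57+3\lambda)r^2
+\lambda(69-3\lambda)qr.$$
This is nonnegative because
$$(140+\lambda+3\lambda^2)(57+3\lambda)-\lambda(69-3\lambda)^2
=84(7\lambda^2-51\lambda+95)>0.$$

\noindent(d) Each triple $(\mu,a,b)=(\mu_j,a_j,b_j)$ gives
$A_1a^2+A_2b^2-A_3ab$, where
$$A_1=4\mu^2+7\mu+24,\qquad A_2=4\mu^2-7\mu+52,\qquad A_3=8\mu^2+49\mu-22.$$
Here $A_1$ and $A_2$ are positive, and
$$4A_1A_2-A_3^2=49(2-\mu)A_4,\qquad A_4=16\mu^2+53\mu+46>0.$$
So this term is nonnegative if $\mu\leq2$.

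\smallskip
For $\mu>2$ we claim that the term (d) becomes nonnegative on adding
$21|h(-\mu)|a^2+21|h(\mu)|b^2$. Indeed, $A_1\geq A_2$ in this range. By
Proposition \ref{weight}(iv), the addition therefore increases
$4A_1A_2-A_3^2$ by at least $84\cdot3.66\,(\mu-2)A_2$. This exceeds
$49(\mu-2)A_4$, since $84\cdot3.66>49\cdot\frac{25}4$ and
$$25A_2-4A_4=36\mu^2-387\mu+1116>0.$$
We have $a_j=-(F_1,J\psi_j)$, and $(J\psi_j)$ is an orthonormal
eigenbasis with eigenvalues $-\mu_j$. The total amount added is thus at
most $21P$. Consequently $Q+21P$ is at least the sum of any one term (c)
and any one term (d) with $\mu\leq2$.

We choose our bases so that $\psi_0=Jz$, with $\mu_0=-1$, and
$f_0=\ell_v/\sqrt m$, with $\lambda_0=2$. Then
$a_0=(F_1,z)=\beta_1$ and $b_0=(F_2,Jz)=\beta_2$. Since $F_1$ has mean
zero and $v^N=v-\ell_vx-\nabla\ell_v$, \eq{XY} gives
$$\|v^N\|\beta_1=(F_1,v^N)=-(q_1,\ell_v)-\tfrac12(\nabla q_1,\nabla\ell_v)
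=-2\sqrt m\,q_{10}.$$
Since $Jv=Jv^N+J\nabla\ell_v$ is a linear field,
$$\|v^N\|=(Jz,Jv)=(F_2,Jv)=\|v^N\|\beta_2+2\sqrt m\,r_{20}.$$
Put $\theta=1-\beta_2$. Keeping just these two terms in \eq{Q}, we get
\begin{align*}
35\beta_1+63\beta_2+21P\geq{}&21\beta_1^2+63\beta_2^2+63\beta_1\beta_2\\
&+\frac{1-3m}{4m}\bigl(\tfrac{77}2\beta_1^2+126\theta^2-126\beta_1\theta\bigr).
\end{align*}
This rearranges to
\begin{align*}
63\theta-28\beta_1+21P\geq{}&\tfrac{21}4\beta_1^2+63(\theta-\tfrac12\beta_1)^2\\
&+\frac{1-3m}{4m}\bigl(7\beta_1^2+126(\theta-\tfrac12\beta_1)^2\bigr)
\geq\frac{7\beta_1^2}{4m}\,.
\end{align*}
Dividing by 21 and using Proposition \ref{weight}(ii), we conclude that
$$h(1)\beta_1+3\beta_2-P\leq3+(1.657-\tfrac43)\beta_1-\frac{\beta_1^2}{12m}
\leq3+3(1.657-\tfrac43)^2m.$$
The last coefficient of $m$ is less than $0.315$.
\end{proof}

\section{Cones of Stability Index One}
\label{class}

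We can now compare the two inequalities.

\begin{thm}\label{full}
Every full associative cone $C$ has $n(C)\geq9$.
\end{thm}

\begin{proof}
Choose an orthonormal basis $v_1,\ldots,v_7$ of $\R^7$ which diagonalises
the form $(\ell_v,\ell_w)$. Put $m_i=\|\ell_{v_i}\|^2$ and
$z_i=v_i^N/\|v_i^N\|$. Then $\sum_im_i=1$. By \eq{gram} and Proposition
\ref{dirac}, the fourteen fields $z_i,Jz_i$ are orthonormal, with
eigenvalues $\pm1$. We include them in the basis $(\psi_j)$.

Suppose that $n(C)\leq8$. The span of the remaining $\psi_j$ with
$|\mu_j|<2$ is invariant under $D$ and $J$. It is therefore either zero,
or 2-dimensional with eigenvalues $\pm\mu$ for some $\mu\in[0,2)$. We
have $\|\Pi\psi_j\|\leq1$, and $h>0$ on $(-2,2)$. So by Proposition
\ref{weight}(iii) these fields contribute less than $6.68$ to the sum in
Theorem \ref{thmfirst}.

If $|\mu_j|\geq2$ then $h(\mu_j)\leq0$, and Bessel's inequality gives
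$$\|\Pi\psi_j\|^2\geq\sum_{i=1}^7\bigl((\psi_j,\Pi z_i)^2+(\psi_j,\Pi Jz_i)^2\bigr).$$
Together these $\psi_j$ contribute at most
$-\sum_i\bigl(P(\Pi z_i)+P(\Pi Jz_i)\bigr)$. Theorems \ref{thmfirst} and
\ref{thmsecond} now give
$$28\leq\sum_{i=1}^7(3+0.315\,m_i)+6.68=27.995,$$
which is a contradiction.
\end{proof}

Theorems \ref{SL} and \ref{full} together give our main result.

\begin{thm}\label{main}
Let $C$ be an associative cone in $\R^7$ which is not a plane. If $C$ is
a Harvey--Lawson $T^2$-cone or a transverse pair of planes, then
$\sind(C)=\sind_-(C)=1$. In every other case
$\sind(C)\geq\sind_-(C)\geq2$.
\end{thm}

We deduce the answer to \cite[Question 1.1]{Bera}, which asks what
conically singular associative 3-folds may occur in generic families with
at most one parameter.

\begin{thm}\label{generic}
Let $M$ be a 7-manifold.
\begin{itemize}
\item[{\rm(i)}] For a comeagre set of coclosed $\G$ structures on $M$,
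there are no conically singular associative 3-folds.
\item[{\rm(ii)}] For a comeagre set of smooth paths of coclosed $\G$
structures on $M$, every conically singular associative 3-fold occurring
along the path has exactly one singular point. The cone at that point is
a Harvey--Lawson $T^2$-cone or a transverse pair of planes.
\end{itemize}
\end{thm}

\begin{proof}
By Theorem \ref{main}, each singular point contributes at least 1 to the
sum in Theorem \ref{beragen}. It contributes at least 2 unless its cone
is one of those in Example \ref{two}.
\end{proof}

These two singularities are the ones whose transitions are predicted in
\cite[Conjectures 4.4 and 5.3]{Joyce} and studied by gluing in
\cite{Bera}. Thus no further conical singularity needs to be added to
Joyce's list. Our results say nothing about singularities whose tangent
cones have higher multiplicity or a singular link, such as the branched
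double covers in \cite[$\S$5.1]{Lotay}.

\end{document}
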